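\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{explanation}[theorem]{Explanation}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ktop}{K^{\mathrm{top}}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator*{\colim}{colim}
\DeclareMathOperator{\cofib}{cofib}

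\title[Spectra from Higher-Rank Graphs]{Realizing Connective Spectra and Kirchberg Algebras by Higher-Rank Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 46L80; Secondary: 19D23, 55P42, 18M05, 22A22}
\keywords{higher-rank graph, permutative category, connective spectrum, Kirchberg algebra, ample groupoid}

\begin{document}

\begin{abstract}
We show that every countable connective spectrum of dimension at most $k$ is the $K$-theory spectrum of a strongly connected aperiodic $k$-graph. The proof treats $k$-graphs as modules over a ring category. As applications, every stable UCT Kirchberg algebra is the $C^*$-algebra of a 2-graph, Matui's HK conjecture fails for 3-graphs, and the $K$-theory of a 3-graph algebra is not determined by the skeleton.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}

The free construction $\bF$ of Elmendorf and Mandell \cite{EM}, from multicategories to permutative categories, is multiplicative. Johnson and Yau \cite{JY} define multilinear functors
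\[
  S \colon \bF\mathsf{M}_1 \times \cdots \times \bF\mathsf{M}_n \to \bF(\mathsf{M}_1 \otimes \cdots \otimes \mathsf{M}_n)
\]
and use them to make $\bF$ a non-symmetric multifunctor. In particular, $\bF$ carries monoids to ring categories.

In this article we use the multiplicativity of $\bF$ on sets, in homotopy coherent form (Convention~\ref{conv:C}), to study the higher-rank graphs of Kumjian and Pask \cite{KP}. A row-finite $k$-graph $\Lambda$ amounts to a module over the ring category $\bF(\NN^k)$ whose underlying permutative category is free. Its homotopy orbits determine a connective spectrum $\bK\Lambda$. When $\Lambda$ has no sources, this is the spectrum that Li \cite{Li} attaches to the path groupoid of $\Lambda$. Its integral homology is the homology of that groupoid, and for finite $k$ its complex $K$-homology is the $K$-theory of $C^*(\Lambda)$.

The realization problem asks which values these invariants take, especially when $C^*(\Lambda)$ is simple. Our main result solves it for the spectrum, and hence for the other two invariants. We say that $\Lambda$ has \emph{Kirchberg type} if it is row-finite, strongly connected, and aperiodic, has infinitely many vertices, and has at least two edges of each color into each vertex (Definition~\ref{def:kgraph}).

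\begin{theorem}\label{thm:main}
Suppose $1 \le k \le \infty$. The following are equivalent for a spectrum $E$.
\begin{enumerate}
\item\label{it:dim} $E$ is connective with countable homotopy groups and, if $k$ is finite, $H_k(E;\ZZ)$ is free and $H_n(E;\ZZ) = 0$ for $n > k$.
\item\label{it:graph} $E \simeq \bK\Lambda$ for a row-finite $k$-graph $\Lambda$.
\item\label{it:kirch} $E \simeq \bK\Lambda$ for a $k$-graph $\Lambda$ of Kirchberg type.
\end{enumerate}
\end{theorem}

We prove Theorem~\ref{thm:main} at the end of Section~\ref{sec:connect}. It is an analogue, for higher-rank graphs, of Thomason's theorem that symmetric monoidal categories realize all connective spectra \cite{Th}.

The principal application, Corollary~\ref{cor:kirchberg}, is that every stable Kirchberg algebra satisfying the universal coefficient theorem (UCT) is the $C^*$-algebra of a 2-graph. Szyma\'nski \cite{Sz} realizes those with free $K_1$ by ordinary graphs, which is essentially the case $k=1$ of Theorem~\ref{thm:main}. For general $K_1$, the closest earlier results that we know leave the class of $k$-graphs. Spielberg \cite{Sp} uses hybrids of 1-graphs and 2-graphs, Katsura \cite{Ka} uses topological graphs, and Ruiz, Sims, and S{\o}rensen \cite{RSS} use direct limits of 2-graph algebras.

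Two further applications concern rank three. For $k \le 2$, the $K$-theory of $C^*(\Lambda)$ depends only on the skeleton of $\Lambda$, by Evans \cite{Ev}, and the path groupoid satisfies Matui's HK conjecture, by Farsi, Kumjian, Pask, and Sims \cite{FKPS}. These papers leave higher ranks open; see also \cite{FGS}. Theorem~\ref{thm:rank3} shows that both statements fail for $k=3$. Finally, the case $k = \infty$ realizes every countable connective spectrum by an amenable minimal groupoid on the Cantor set (Corollary~\ref{cor:groupoids}).

\subsection*{Outline}
Sections~\ref{sec:free} and~\ref{sec:graphs} contain background on free permutative categories and higher-rank graphs, and the definition of $\bK\Lambda$. Section~\ref{sec:compare} relates this spectrum to the path groupoid and its $C^*$-algebra.

The proof of Theorem~\ref{thm:main} occupies the next three sections. In Section~\ref{sec:change} we use the multiplicativity of $\bF$ to define a change of variables for $k$-graphs. In Section~\ref{sec:graded} we turn a cell structure on $E$ into a graded $k$-graph, and in Section~\ref{sec:connect} we make that graph strongly connected. The applications are in Section~\ref{sec:app}.

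\section{Free Permutative Categories}\label{sec:free}

In this section we collect the properties of $\bF$ that we need. We apply it to sets, viewed as multicategories with only identity operations. The tensor product of two such multicategories is their Cartesian product.

\begin{definition}
For a set $V$, the permutative category $\bF V$ has as objects the finite lists in $V$, and as morphisms the bijections that preserve entries. Its sum $\oplus$ is concatenation. The bilinear functor
\[
  S \colon \bF V \times \bF W \to \bF(V \times W)
\]
of \cite[Section~7]{JY} sends lists $(v_i)$ and $(w_j)$ to the list of all pairs $(v_i,w_j)$.
\end{definition}

Since we take homotopy colimits, we use this structure in its homotopy coherent form.

\begin{convention}\label{conv:C}
Let $\cC$ denote the $\infty$-category of $E_\infty$-spaces. All colimits are $\infty$-categorical. We use the following facts from \cite{Se,GGN,HA}.
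\begin{enumerate}
\item $\cC$ is presentable, and its finite coproducts are also products. We write $\oplus$ for coproducts. The symmetric monoidal groupoids form a full subcategory.
\item The forgetful functor from $\cC$ to spaces preserves sifted colimits. Its left adjoint agrees with $\bF$ on sets and is also denoted $\bF$.
\item $\cC$ has a symmetric monoidal product $\otimes$, preserving colimits in each variable, for which $\bF$ is symmetric monoidal. Thus $S$ becomes an equivalence $\bF V \otimes \bF W \simeq \bF(V \times W)$, and the unit is $\bF(*)$.
\item Segal's functor $K$ from $\cC$ to spectra is symmetric monoidal and preserves colimits, and $K\bF \simeq \Sigma^\infty_+$. If $X$ is \emph{grouplike}, meaning that $\pi_0X$ is a group, then $X \simeq \Omega^\infty KX$.
\end{enumerate}
\end{convention}

\begin{explanation}[Spans]\label{expl:spans}
The space of maps $\bF V \to \bF W$ is the groupoid $(\bF W)^V$. It is equivalent to the groupoid of spans of sets $V \leftarrow A \to W$ with finite fibers over $V$, and composition corresponds to the fiber product of spans. So the objects $\bF V$ span a full subcategory of $\cC$ equivalent to the $(2,1)$-category of such spans. The induced map on $\pi_0 \bF V = \NN[V]$ is the \emph{matrix} of the span.
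\end{explanation}

Colimits of free objects are rarely free. The next lemma gives a case in which they are.

\begin{lemma}[Elimination of Generators]\label{lem:elim}
Suppose given sets $Q \subset V$, a map $\beta \colon \bF Q \to \bF V$, and a function $\rho \colon Q \to \NN$. Suppose $\rho(q') < \rho(q)$ whenever $q' \in Q$ occurs in the list $\beta(q)$. Let $C$ be the coequalizer of $\beta$ and the inclusion $\bF Q \to \bF V$. Then $\bF(V \smallsetminus Q) \to C$ is an equivalence.
\end{lemma}

\begin{proof}
Let $Q_r = \{q : \rho(q) < r\}$. Both maps restrict to maps
\[
  \bF Q_r \to \bF\big((V \smallsetminus Q) \cup Q_r\big),
\]
with coequalizer $C_r$. Then $C_0 = \bF(V \smallsetminus Q)$ and $C = \colim_r C_r$. To extend a map $C_r \to Y$ over $C_{r+1}$ is to choose, for each $q$ with $\rho(q) = r$, a point of $Y$ and a path from it to the image of $\beta(q)$. The space of such choices is contractible, so each $C_r \to C_{r+1}$ is an equivalence.
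\end{proof}

\section{Higher-Rank Graphs as Modules}\label{sec:graphs}

In this section we recall higher-rank graphs from \cite{KP} and describe them in terms of $\bF$. For $0 \le k \le \infty$, let $P = P_k$ be the free commutative monoid on $k$ generators $e_1, e_2, \ldots$, and let $\Gamma$ be its group completion. Both have the coordinatewise order, and $|n|$ is the sum of the coordinates of $n$.

\begin{definition}\label{def:kgraph}
A \emph{$k$-graph} is a countable category $\Lambda$ with a \emph{degree} functor $d \colon \Lambda \to P$ such that each morphism of degree $m+n$ factors uniquely as $\mu\nu$ with $d(\mu) = m$ and $d(\nu) = n$.

The objects are \emph{vertices}, the morphisms are \emph{paths}, and the paths of degree $e_i$ are \emph{edges of color $i$}. The vertices and colored edges form the \emph{skeleton}. We write $\Lambda^n$ for the set of paths of degree $n$, write $r$ and $s$ for range and source, and put $v\Lambda^n = \Lambda^n \cap r^{-1}(v)$.

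An \emph{infinite path} is a family $x = (\lambda_n \in \Lambda^n)_{n \in P}$ in which $\lambda_m$ is a left factor of $\lambda_n$ whenever $m \le n$. Removing the left factor of degree $m$ gives the \emph{shift} $\sigma^m x$. We say that $\Lambda$
\begin{itemize}
\item is \emph{row-finite} if each $v\Lambda^n$ is finite;
\item has \emph{no sources} if each $v\Lambda^n$ is nonempty;
\item is \emph{strongly connected} if there is a path from each vertex to each vertex;
\item is \emph{aperiodic} if each vertex is the range of an infinite path whose shifts are pairwise distinct; and
\item has \emph{Kirchberg type} if it has these four properties, $\Lambda^0$ is infinite, and each $v\Lambda^{e_i}$ has at least two elements.
\end{itemize}
From now on all $k$-graphs are row-finite. We define operators on $\NN[\Lambda^0]$ by
\[
  T^n v = \sum_{\lambda \in v\Lambda^n} s(\lambda).
\]
The $T_i = T^{e_i}$ are the \emph{vertex matrices}. They determine the skeleton up to isomorphism.
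\end{definition}

\begin{definition}
Suppose $\Lambda$ has no sources. The space $\Lambda^\infty$ of infinite paths has a basis of nonempty compact open sets $Z(\lambda) = \{\lambda z\}$. The \emph{path groupoid} is
\[
  \cG_\Lambda = \{(x, m-n, y) \in \Lambda^\infty \times \Gamma \times \Lambda^\infty : \sigma^m x = \sigma^n y\},
\]
where $(x,\gamma,y)$ is an arrow from $y$ to $x$. It has a basis of compact open bisections
\[
  Z(\mu,\nu) = \{(\mu z,\, d(\mu)-d(\nu),\, \nu z)\}, \qquad s(\mu) = s(\nu).
\]
This groupoid is second countable, Hausdorff, ample, and amenable; see \cite{KP}, and \cite{RW} for $k = \infty$. For finite $k$ we have $C^*(\Lambda) \cong C^*(\cG_\Lambda)$.
\end{definition}

An ample groupoid is \emph{purely infinite} if each compact open set of units contains two disjoint images of itself under bisections \cite{Ma1}. A \emph{Kirchberg algebra} is a separable, nuclear, simple, purely infinite $C^*$-algebra.

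\begin{lemma}\label{lem:type}
Suppose $k \ge 1$ and $\Lambda$ has Kirchberg type. Then $\cG_\Lambda$ is minimal, topologically principal, and purely infinite. If $k$ is finite, then $C^*(\Lambda)$ is a stable UCT Kirchberg algebra.
\end{lemma}

\begin{proof}
By strong connectivity, each orbit meets each $Z(\lambda)$. An infinite path with distinct shifts has trivial isotropy, and its orbit is dense. Two edges in $v\Lambda^{e_1}$ extend to paths $\mu,\nu$ with source $v$, and then $Z(\mu)$ and $Z(\nu)$ are disjoint copies of $Z(v)$ inside $Z(v)$. Each compact open set is a disjoint union of sets $Z(\lambda)$, which are copies of $Z(s(\lambda))$. This proves the first assertion.

For finite $k$, the algebra is simple, nuclear, and satisfies the UCT by \cite[4.8 and~5.5]{KP}. It is purely infinite by \cite[2.4]{AD}, since $\cG_\Lambda$ is topologically principal and locally contracting. It has no unit because $\Lambda^0$ is infinite, so it is stable by Zhang's dichotomy \cite[4.1.3]{Ro}.
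\end{proof}

\subsection*{Modules}

\begin{definition}
Let $R = R_k = \bF P$. This is the ring category associated to the monoid $P$ by \cite{JY}, with product given by $S$ followed by addition in $P$. We view it as an associative algebra in $\cC$. We write $t^n$ for the list with the single entry $n$, and $t_i = t^{e_i}$. A \emph{module} is a left $R$-module in $\cC$, or equivalently a functor $BP \to \cC$, where $BP$ is $P$ viewed as a category with one object.
\end{definition}

The next statement is a form of the description of $k$-graphs as product systems of graphs, due to Fowler and Sims \cite{FS}.

\begin{proposition}\label{prop:modules}
Suppose $V$ is a countable set. Up to equivalence, module structures on $\bF V$ correspond to $k$-graphs with vertex set $V$. The action of $t^n$ has matrix $T^n$.
\end{proposition}

\begin{proof}
By Explanation~\ref{expl:spans}, a module structure is a normal pseudofunctor from $BP$ to spans. It consists of spans $V \leftarrow \Lambda^n \to V$ with finite left fibers and $\Lambda^0 = V$, together with associative and unital isomorphisms of spans
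\[
  \Lambda^m \times_V \Lambda^n \cong \Lambda^{m+n}.
\]
Associativity and unity say that these maps are the composition of a category. Their bijectivity is the unique factorization property.
\end{proof}

We use the same symbol for a $k$-graph and its module.

\begin{definition}\label{def:K}
The \emph{$K$-theory spectrum} of a module $X$ is
\[
  \bK X = K\big(\colim_{BP} X\big) \simeq \colim_{BP} KX.
\]
\end{definition}

\begin{lemma}\label{lem:necessary}
For each $k$-graph $\Lambda$, the spectrum $\bK\Lambda$ satisfies Theorem~\ref{thm:main}~\eqref{it:dim}. Its homology depends only on the vertex matrices.
\end{lemma}

\begin{proof}
It is a colimit of $\Sigma^\infty_+\Lambda^0$ over a countable category, so it is connective with countable homotopy groups. Its homology is $\mathrm{Tor}_*^{\ZZ[P]}(\ZZ,\ZZ[\Lambda^0])$. For finite $k$ this is computed by the Koszul complex of $1-T_1, \ldots, 1-T_k$, which consists of free abelian groups in degrees $0$ through $k$.
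\end{proof}

\section{Two Comparisons}\label{sec:compare}

Throughout this section $\Lambda$ is a $k$-graph with no sources. The results here interpret $\bK\Lambda$ and are needed only in Section~\ref{sec:app}.

\subsection*{Comparison with the Path Groupoid}

\begin{definition}
Let $\cB$ be the permutative category that Li \cite{Li} associates to $\cG_\Lambda$. An object is a finite list $U$ of compact open subsets of $\Lambda^\infty$, which we identify with their disjoint union. A morphism $U \to U'$ is a matrix of compact open bisections whose sources partition $U$ and whose ranges partition $U'$. Li's spectrum is $K\cB$.

For a $\Gamma$-set $Y$, let $\cB(Y)$ be the permutative groupoid of pairs $(U,g)$ with $U \in \cB$ and $g \colon U \to Y$ locally constant. A morphism $(U,g) \to (U',g')$ is a morphism of $\cB$ such that $g'(x) = \gamma \cdot g(y)$ for each of its arrows $(x,\gamma,y)$. This is functorial in $Y$, and $\cB(*) = \cB$.
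\end{definition}

The following is analogous to the homotopy orbit theorem for scissors congruence $K$-theory in \cite{BGMMZ}.

\begin{proposition}\label{prop:Li}
There are equivalences
\[
  \colim_{n \in (P,\le)} \bF\Lambda^0 \simeq \cB(\Gamma)
  \quad\text{and}\quad
  \colim_{BP} \Lambda \simeq \cB(\Gamma)_{h\Gamma} \simeq \cB
\]
in $\cC$, where the first colimit is taken along the action maps. Hence $\bK\Lambda \simeq K\cB$.
\end{proposition}

\begin{proof}
Send a vertex $v$ to $(Z(v),0) \in \cB(\Gamma)$. The bisections $Z(\lambda,s(\lambda))$ give isomorphisms
\begin{equation}\label{eq:cut}
  \bigoplus_{\lambda \in v\Lambda^n} \big(Z(s(\lambda)),\gamma\big) \cong \big(Z(v),\gamma+n\big)
\end{equation}
that are compatible with composition of paths. So we have a $P$-equivariant map $\bF\Lambda^0 \to \cB(\Gamma)$. The left Kan extension of $\Lambda$ along $BP \to B\Gamma$ has underlying object $\colim_n \bF\Lambda^0$. The induced $\Gamma$-equivariant map to $\cB(\Gamma)$ sends $v$ in the $n$th term to $(Z(v),-n)$.

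This map is essentially surjective. Indeed, each object is isomorphic to a finite sum of objects $(Z(v),\gamma)$, and \eqref{eq:cut} lets us replace all the labels $\gamma$ by one label $-n$. A morphism between sums of objects $(Z(v),-n)$ consists of arrows of the form $(x,0,y)$. By compactness, for large $m$ it is a union of sets $Z(\mu,\nu)$ with $d(\mu) = d(\nu) = m$. For fixed $m$ these sets are nonempty and pairwise disjoint. So the morphism comes from a unique morphism in the $(n+m)$th term, and the map is fully faithful. This proves the first equivalence, and the second follows by taking homotopy orbits.

The functor $\cB(-)$ preserves coproducts, because a locally constant function on a compact space takes finitely many values. Therefore the simplicial object $\cB(\Gamma^{\bullet+1})$, with the diagonal actions, is the bar construction whose realization is $\cB(\Gamma)_{h\Gamma}$. It is also the \v{C}ech nerve of $\cB(\Gamma) \to \cB$, which is a surjective covering of groupoids. Realizations in $\cC$ are computed in spaces, so its realization is $\cB$.
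\end{proof}

\subsection*{Comparison with the $C^*$-Algebra}

We use three known facts.
\begin{enumerate}
\item Operator $K$-theory lifts to a functor $\Ktop$ from $C^*$-algebras to $KU$-modules; see \cite{BEL}. It receives a natural map from the Segal $K$-theory of the groupoid of matrix projections and partial isometries, taking each projection to its class.
\item If $\ZZ^k$ acts on a separable $C^*$-algebra $A$, then $\Ktop(A)_{h\ZZ^k} \simeq \Ktop(A \rtimes \ZZ^k)$. This is the Baum--Connes isomorphism with coefficients \cite{HK}, in the form given by \cite{Kr}.
\item For finite $k$, let $A$ be the $C^*$-algebra of the skew product of $\cG_\Lambda$ by $(x,\gamma,y) \mapsto \gamma$, a groupoid with unit space $\Lambda^\infty \times \Gamma$. Then $A \rtimes \Gamma$ is stably isomorphic to $C^*(\Lambda)$. Moreover $A$ is AF, and $K_0(A) = \colim_n \ZZ[\Lambda^0]$, where $v$ in the $n$th term is the class of the characteristic function of $Z(v) \times \{-n\}$. See \cite[Section~5]{KP} and \cite[Section~3]{Ev}.
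\end{enumerate}

\begin{proposition}\label{prop:KU}
For finite $k$, there is an isomorphism $K_*(C^*(\Lambda)) \cong KU_*(\bK\Lambda)$.
\end{proposition}

\begin{proof}
Send $(U,g) \in \cB(\Gamma)$ to the diagonal projection over $A$ given by the characteristic function of the graph of $g$. Send morphisms to the corresponding partial isometries. This is a $\Gamma$-equivariant strict symmetric monoidal functor. By (1), it gives an equivariant map of $KU$-modules
\[
  KU \wedge K\cB(\Gamma) \to \Ktop(A).
\]
By Proposition~\ref{prop:Li}, the source has $\pi_0 = \colim_n \ZZ[\Lambda^0]$ and $\pi_1 = 0$. So the map is an equivalence by (3). Now take homotopy orbits and apply (2), (3), and Proposition~\ref{prop:Li}.
\end{proof}

\section{A Non-Symmetric Change of Variables}\label{sec:change}

The spectrum $\bK X$ is obtained from $KX$ by setting each $t_i$ equal to $1$. It is easier to control the result of setting each $t_i$ equal to $0$. In this section we pass from one to the other.

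\begin{definition}
Since $\NN$ is the free associative monoid on a point and $\bF$ is multiplicative, $R_1 = \bF\NN$ is the free associative algebra in $\cC$ on one generator $t$. So there are algebra maps
\[
  \theta \colon R_1 \to R_1
  \quad\text{and}\quad
  \varepsilon_0, \varepsilon_1 \colon R_1 \to \bF(*)
\]
given by $\theta(t) = 1 \oplus t$, $\varepsilon_0(t) = 0$, and $\varepsilon_1(t) = 1$. They satisfy $\varepsilon_0\theta \simeq \varepsilon_1$.

The functor $S$ gives an equivalence of algebras $R_1^{\otimes k} \simeq R_k$. For $k=\infty$, the tensor power means the colimit of the finite powers along the unit maps. Taking tensor powers, we obtain algebra maps
\[
  \theta \colon R_k \to R_k
  \quad\text{and}\quad
  \varepsilon_0, \varepsilon_1 \colon R_k \to \bF(*)
  \quad\text{with}\quad \varepsilon_0\theta \simeq \varepsilon_1.
\]
For a module $X$, let $\theta^*X$ be its restriction along $\theta$, and let
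\[
  \bL X = \bL_k X = \Sph \wedge_{KR} KX
\]
be the extension of scalars along $K\varepsilon_0$.
\end{definition}

\begin{explanation}\label{expl:L}
The functor $\bL_k$ preserves colimits, and $\bL_0 = K$. For $1 \le k < \infty$, an $R_k$-module is an $R_{k-1}$-module with an endomorphism $t_k$, and
\[
  \bL_k X \simeq \cofib\big(t_k \colon \bL_{k-1}X \to \bL_{k-1}X\big).
\]
For $j \le k \le \infty$ and an $R_j$-module $X$, transitivity of extension of scalars gives $\bL_k(R_k \otimes_{R_j} X) \simeq \bL_j X$.
\end{explanation}

\begin{proposition}\label{prop:change}
Suppose $\Omega$ is a $k$-graph with vertex matrices $T_i$. Then $\theta^*\Omega$ is a $k$-graph with the same vertices and with vertex matrices $1+T_i$. Moreover,
\[
  \bK(\theta^*\Omega) \simeq \bL\Omega.
\]
\end{proposition}

\begin{proof}
Restriction does not change the underlying object, so the first assertion follows from Proposition~\ref{prop:modules}. The ring spectrum $KR_1$ is free on $t$, and $t \mapsto t-1$ defines an inverse to $K\theta$. Taking tensor powers, $K\theta$ is an equivalence for every $k$. Homotopy orbits are given by extension of scalars along $K\varepsilon_1$. Writing $(-)_!$ for extension of scalars, we have
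\[
  \bK(\theta^*\Omega) \simeq (K\varepsilon_0)_!\,(K\theta)_!\,(K\theta)^* K\Omega \simeq (K\varepsilon_0)_!\, K\Omega = \bL\Omega. \qedhere
\]
\end{proof}

\begin{remark}
The map $\theta$ is not a map of commutative algebras. The multiplicative symmetry is the identity on $t \cdot t$, but it exchanges the two copies of $t$ in $(1 \oplus t)\cdot(1 \oplus t)$. As in \cite{JY}, it is the associative structure that is transported. This suffices to supply the factorization rules of $\theta^*\Omega$.
\end{remark}

\section{From Spectra to Graded Graphs}\label{sec:graded}

In this section we realize a given spectrum as $\bL\Omega$ for a $k$-graph $\Omega$ of a special form. Cubical diagrams of spans are used to build spectra in a related way by Lawson, Lipshitz, and Sarkar \cite{LLS}.

\subsection*{Simplicial Resolutions}

A diagram in $\cC$ is \emph{termwise free} if each of its values is $\bF$ of a countable set. A simplicial object is \emph{$k$-skeletal} if it is left Kan extended from $\Delta_{\le k}^\op$; for $k=\infty$ this is no condition. The $k$-skeletal objects are closed under colimits. They include $\bF\Theta$, formed termwise, for each simplicial set $\Theta$ of dimension at most $k$.

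\begin{lemma}\label{lem:approx}
Suppose $Y$ is a simplicial space and $n \ge 1$. Each map $S^{n-1} \to |Y|$ is homotopic to the realization of a map of simplicial spaces $\Theta \to Y$, where $\Theta$ is an iterated barycentric subdivision of $\partial\Delta^n$.
\end{lemma}

\begin{proof}
Represent $Y$ by a Reedy fibrant bisimplicial set. Let $Y_{\bullet,q}$ be the simplicial set whose $p$-simplices are the $q$-simplices of $Y_p$. The matching maps of $Y$ are Kan fibrations, so they have the right lifting property for each vertex $\Delta^0 \to \Delta^q$. Equivalently, each vertex map $Y_{\bullet,q} \to Y_{\bullet,0}$ is a trivial Kan fibration. Thus $q \mapsto Y_{\bullet,q}$ is homotopically constant, and the inclusion of vertices $Y_{\bullet,0} \to Y$ is an equivalence on realizations. Now apply simplicial approximation to $Y_{\bullet,0}$.
\end{proof}

\begin{proposition}\label{prop:resolve}
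Suppose $k \ge 1$ and $E$ satisfies Theorem~\ref{thm:main}~\eqref{it:dim}. There is a termwise free, $k$-skeletal simplicial object $D$ in $\cC$ with $D_0 \ne 0$ and $K|D| \simeq E$.
\end{proposition}

\begin{proof}
By a homology decomposition, $E$ has a CW structure with countably many cells, all of dimension between $0$ and $k$. After adding a canceling pair of cells, we may assume that the set $V$ of $0$-cells is nonempty. Let $E^n$ be the $n$-skeleton. We construct termwise free, $k$-skeletal objects $D^0 \to D^1 \to \cdots$ with $|D^n|$ grouplike, and with compatible equivalences $K|D^n| \simeq E^n$.

Let $\bar V$ be a second copy of $V$. Form $D^0$ from the constant object $\bF(V \sqcup \bar V)$ by a pushout along
\[
  \bF(V \times \partial\Delta^1) \to \bF(V \times \Delta^1)
\]
that joins each $v \oplus \bar v$ to $0$. Then $|D^0|$ is grouplike, and $K|D^0| \simeq \Sigma^\infty_+V = E^0$.

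Suppose $D^{n-1}$ is given, with $1 \le n \le k$. Since $|D^{n-1}| \simeq \Omega^\infty E^{n-1}$, the attaching map of an $n$-cell is represented by a pointed map $\alpha \colon S^{n-1} \to |D^{n-1}|$. Lemma~\ref{lem:approx} gives a corresponding map $\bF\Theta \to D^{n-1}$. Define $D^n$ by pushing out along
\[
  \bF\Theta \to \bF(\Theta \star \Delta^0)
\]
for all the $n$-cells at once.

In each simplicial degree this adds countably many free generators. The cone $\Theta \star \Delta^0$ has dimension $n$, so $D^n$ is $k$-skeletal. The monoid $\pi_0|D^n|$ is a quotient of $\pi_0|D^{n-1}|$, so it is a group. On spectra we have pushed out along $\Sigma^\infty_+S^{n-1} \to \Sph$, whose fiber is $\Sigma^\infty S^{n-1}$. This attaches an $n$-cell along $\alpha$, so $K|D^n| \simeq E^n$. Finally, let $D = \colim_n D^n$.
\end{proof}

\subsection*{Graded Graphs}

\begin{definition}\label{def:graded}
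A \emph{graded} $k$-graph is a $k$-graph $\Omega$ with a \emph{height} function $h \colon \Omega^0 \to \ZZ$ and a set $W$ of vertices of height zero, subject to the following conditions.
\begin{enumerate}
\item[(G1)] $\Omega$ has no sources.
\item[(G2)] Each vertex in $T_i v$ has height $h(v)+1$.
\item[(G3)] For $n \in P$ and $w \in W$, the element $T^n w$ is a single vertex, denoted $t^n w$. The function $(n,w) \mapsto t^n w$ is injective.
\item[(G4)] For each vertex $v$, some $T^m v$ contains a vertex of the form $t^n w$.
\end{enumerate}
A module map between graded $k$-graphs is \emph{homogeneous} if its matrix relates only vertices of equal height.
\end{definition}

\begin{definition}\label{def:M}
Suppose $1 \le k < \infty$, and suppose given $R_{k-1}$-modules and maps
\[
  B \xleftarrow{\ f\ } A \xrightarrow{\ g\ } C.
\]
Define an $R_k$-module $\bM(f,g)$ as follows.
\begin{description}
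\item[Underlying Module] As an $R_{k-1}$-module it is $\bigoplus_{m \in \ZZ} M_m$, where
\[
  M_m = \begin{cases} A \oplus A & \text{if } m < 0,\\ B \oplus C \oplus A & \text{if } m \ge 0. \end{cases}
\]
\item[Last Variable] The endomorphism $t_k$ maps $M_m$ to $M_{m+1}$. It is the identity for $m \ne -1$, and for $m=-1$ it is
\begin{equation}\label{eq:matrix}
  \begin{pmatrix} f & 0 \\ 0 & g \\ 1 & 1 \end{pmatrix} \colon A \oplus A \to B \oplus C \oplus A.
\end{equation}
\end{description}
This construction is functorial in the diagram $(f,g)$. The inclusion of $B$ in $M_0$ induces a module map
\begin{equation}\label{eq:iota}
  \iota \colon R_k \otimes_{R_{k-1}} B \to \bM(f,g),
\end{equation}
which is the inclusion of all the summands $B$.
\end{definition}

\begin{lemma}\label{lem:M}
The following statements hold for Definition~\ref{def:M}.
\begin{enumerate}
\item $\bL_k\bM(f,g)$ is naturally the pushout of
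\[
  \bL_{k-1}B \leftarrow \bL_{k-1}A \to \bL_{k-1}C,
\]
and $\bL_k\iota$ is the canonical map from $\bL_{k-1}B$.
\item If $A$, $B$, and $C$ are graded $(k-1)$-graphs and $f$ and $g$ are homogeneous, then $\bM(f,g)$ is a graded $k$-graph. A homogeneous map of such diagrams induces a homogeneous map.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), we omit $\bL_{k-1}$ from the notation. By Explanation~\ref{expl:L}, $\bL_k\bM(f,g)$ is the sum of the cofibers of the maps $M_m \to M_{m+1}$. So it is the cofiber of \eqref{eq:matrix}. The arrow \eqref{eq:matrix} maps to the identity arrow of $A$, by addition on the source and projection on the target. The fiber of this map of arrows is $(f,-g) \colon A \to B \oplus C$. Hence \eqref{eq:matrix} has the same cofiber as $(f,-g)$, which is the pushout. These identifications are natural and are the identity on $B$.

For (2), the underlying object is a countable sum of free objects, so $\bM(f,g)$ is a $k$-graph. Give the copy in $M_m$ of a vertex $v$ the height $h(v)+m$. Let $W$ be the union of the three given sets in $M_0$. Condition (G1) holds in color $k$ because of the last row of \eqref{eq:matrix}, and (G2) holds because $f$ and $g$ are homogeneous. Condition (G3) holds because $t_k$ is the identity from $M_m$ to $M_{m+1}$ for $m \ge 0$. For (G4), apply $T_k$ until $m \ge 0$, and then use (G4) in a summand of $M_m$. An induced map acts summandwise, so it is homogeneous.
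\end{proof}

\begin{definition}\label{def:Phi}
For finite $k$, let $J_k$ be the poset of nonempty subsets of $\{0,\ldots,k\}$, ordered by reverse inclusion. We define a functor $\Phi_k$ from diagrams $D \colon J_k \to \cC$ to $R_k$-modules by induction. Let $\Phi_0 D = D(\{0\})$. For $k \ge 1$, the maps
\begin{equation}\label{eq:span}
  D(I) \leftarrow D(I \cup \{k\}) \to D(\{k\}), \qquad I \in J_{k-1},
\end{equation}
are maps of $J_{k-1}$-diagrams. Apply $\Phi_{k-1}$ to them, and then apply $\bM$, to obtain $\Phi_k D$.

A simplicial object gives a $J_k$-diagram by viewing each $I$ as a finite ordered set. We apply $\Phi_k$ to simplicial objects in this way.
\end{definition}

\begin{lemma}\label{lem:Phi}
Suppose $k$ is finite and $D$ is a simplicial object in $\cC$.
\begin{enumerate}
\item There is a natural equivalence $\bL_k\Phi_kD \simeq \colim_{\Delta_{\le k}^\op} KD$. Under it, \eqref{eq:iota} induces the canonical map from the colimit over $\Delta_{\le k-1}^\op$.
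\item If $D$ is termwise free, then $\Phi_kD$ is a graded $k$-graph. Maps between termwise free objects induce homogeneous maps.
\end{enumerate}
\end{lemma}

\begin{proof}
The colimit of a $J_k$-diagram is the pushout of the colimits of the three diagrams in \eqref{eq:span}. Here the constant diagram has colimit $D(\{k\})$, since $J_{k-1}$ has an initial object. By Lemma~\ref{lem:M}~(1) and induction, $\bL_k\Phi_kD \simeq \colim_{J_k} KD$ for all $J_k$-diagrams, compatibly with $\iota$. The functor $J_k \to \Delta^\op_{\le k}$ is cofinal by \cite[1.2.4.17]{HA}, which proves (1).

Statement (2) follows for all $J_k$-diagrams from Lemma~\ref{lem:M}~(2) and induction. For $k=0$, take $h=0$ and let $W$ consist of all vertices.
\end{proof}

\begin{proposition}\label{prop:graded}
Suppose $k \ge 1$ and $E$ satisfies Theorem~\ref{thm:main}~\eqref{it:dim}. There is a nonempty graded $k$-graph $\Omega$ with $\bL\Omega \simeq E$.
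\end{proposition}

\begin{proof}
Take $D$ from Proposition~\ref{prop:resolve}. If $k$ is finite, let $\Omega = \Phi_kD$. It is nonempty because $D_0$ is a summand. Since $D$ is $k$-skeletal, Lemma~\ref{lem:Phi} gives $\bL\Omega \simeq K|D| \simeq E$.

If $k = \infty$, use the maps \eqref{eq:iota} to define
\[
  \Omega = \colim_{j<\infty}\, R_\infty \otimes_{R_j} \Phi_jD.
\]
The $j$th term is free on the pairs $(n,v)$, where $v$ is a vertex of $\Phi_jD$ and $n \in P_\infty$ has its first $j$ coordinates zero. It is graded, with height $|n|+h(v)$ and with the same set $W$ as $\Phi_jD$. The transition maps are module maps induced by injections of vertex sets, and they preserve heights and the sets $W$. So $\Omega$ is free on the union of these vertex sets and inherits (G1)--(G4). By Explanation~\ref{expl:L} and Lemma~\ref{lem:Phi},
\[
  \bL\Omega \simeq \colim_j\, \colim_{\Delta_{\le j}^\op} KD \simeq K|D| \simeq E. \qedhere
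\]
\end{proof}

\section{Strongly Connected Realizations}\label{sec:connect}

A graded graph is far from strongly connected, since the operators $T_i$ raise heights. In this section we repair this by adjoining formal differences of vertices, which does not change the group completion. Throughout, $k \ge 1$ and $(\Omega,h,W)$ is a nonempty graded $k$-graph with vertex set $V$. By (G4), the set $W$ is nonempty.

\begin{definition}\label{def:prime}
Choose a sequence $u_1, u_2, \ldots$ in which each element of $V$ occurs infinitely often. Choose a strictly increasing sequence $0 = d_0 < d_1 < \cdots$ that is cofinal in $P$ and satisfies
\begin{equation}\label{eq:large}
  |d_j| > h(u_j) \qquad\text{for } j \ge 1.
\end{equation}
Put $\delta_j = d_j - d_{j-1}$. We define a module $\Omega'$ as follows.
\begin{description}
\item[Generators] Let $\widetilde\Omega$ be the sum of $\Omega$ and the free module on symbols $w_j$, for $w \in W$ and $j \ge 1$. Put $w_0 = w$. Then $\widetilde\Omega$ is a $k$-graph with no sources and with vertex set
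\[
  \widetilde V = V \sqcup \{t^n w_j : n \in P,\ w \in W,\ j \ge 1\}.
\]
We write $T^n$ for its operators and set $h(t^n w_j) = |n| + |d_j|$. So (G2) still holds.
\item[Relations] Let $\Omega'$ be the coequalizer of the two module maps
\[
  \bigoplus_{w \in W,\ j \ge 1} R \rightrightarrows \widetilde\Omega
\]
that send the generator indexed by $(w,j)$ to
\[
  t^{\delta_j} w_{j-1} \qquad\text{and}\qquad w_j \oplus u_j,
\]
respectively.
\end{description}
\end{definition}

\begin{lemma}\label{lem:sameK}
The map $\Omega \to \Omega'$ induces an equivalence $\bL\Omega \simeq \bL\Omega'$.
\end{lemma}

\begin{proof}
The cofiber of $K\Omega \to K\Omega'$ is the cofiber of an endomorphism of the free $KR$-module on the $w_j$ with $j \ge 1$. This module is a wedge of copies of $\Sph$. On $H_0$ the endomorphism is the $\ZZ[P]$-linear map given by
\[
  w_1 \mapsto w_1 \qquad\text{and}\qquad w_j \mapsto w_j - t^{\delta_j}w_{j-1} \quad\text{for } j \ge 2.
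\]
This map is unitriangular and hence invertible. So $K\Omega \to K\Omega'$ is an equivalence of $KR$-modules.
\end{proof}

\begin{lemma}\label{lem:isgraph}
Let $Q \subset \widetilde V$ be the set of vertices $t^n w_{j-1}$ with $w \in W$, $j \ge 1$, and $n \ge \delta_j$. Then $\Omega'$ is a $k$-graph with vertex set $V' = \widetilde V \smallsetminus Q$.
\end{lemma}

\begin{proof}
Colimits of modules are computed in $\cC$. By (G3), the first map of Definition~\ref{def:prime} identifies its source with $\bF Q$. The second map is then
\[
  \beta(t^n w_{j-1}) = t^{n-\delta_j} w_j \oplus t^{n-\delta_j} \cdot u_j,
\]
where the last summand lists the vertices in $T^{n-\delta_j}u_j$. The first entry on the right has the same height as $t^n w_{j-1}$ and a smaller exponent. The other entries have smaller height, by (G2) and \eqref{eq:large}.

For $q = t^n w_j \in Q$, put $\rho(q) = h(q)^2 + |n|$. Since $0 \le |n| \le h(q)$, an element of $Q$ of smaller height has a smaller value of $\rho$. So Lemma~\ref{lem:elim} applies, and the underlying object of $\Omega'$ is $\bF V'$. Now use Proposition~\ref{prop:modules}.
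\end{proof}

\begin{explanation}[The Vertex Matrices of $\Omega'$]\label{expl:matrices}
On components, $\widetilde\Omega \to \Omega'$ is an additive map
\[
  [-] \colon \NN[\widetilde V] \to \NN[V'].
\]
It is determined recursively by $[y] = y$ for $y \in V'$ and
\begin{equation}\label{eq:relation}
  [t^n w_{j-1}] = [t^{n-\delta_j} w_j] + [T^{n-\delta_j} u_j] \qquad\text{for } n \ge \delta_j.
\end{equation}
We write $N^n$ and $N_i$ for the operators of $\Omega'$. They satisfy $N^n[y] = [T^n y]$. Induction on $\rho$ gives the following two facts.
\begin{enumerate}
\item[(a)] For each $y \in \widetilde V$, the element $[y]$ is one vertex of height $h(y)$ plus a sum of vertices of smaller height.
\item[(b)] For $y = t^n w$ with $w \in W$, that leading vertex is $t^{n-d_j}w_j$, where $j$ is the largest index with $d_j \le n$. In particular, it determines $n$.
\end{enumerate}
By (a), each $N_i v$ is nonzero, and its vertices have height at most $h(v)+1$.
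\end{explanation}

\begin{lemma}\label{lem:connected}
The $k$-graph $\Omega'$ is strongly connected.
\end{lemma}

\begin{proof}
Fix $v \in V'$. Let $Y$ be the set of $y \in \widetilde V$ such that $[y] \le N^m v$ coefficientwise for some $m$. It suffices to show $Y = \widetilde V$. The set $Y$ contains $v$ and has two closure properties.
\begin{itemize}
\item If $y \in Y$, then each vertex in each $T^n y$ lies in $Y$.
\item If $t^n w_{j-1} \in Y$ and $n \ge \delta_j$, then $t^{n-\delta_j}w_j$ and each vertex in $T^{n-\delta_j}u_j$ lie in $Y$, by \eqref{eq:relation}.
\end{itemize}

Either $v$ has the form $t^n w_j$ or (G4) applies to it. So $Y$ contains some $t^n w_j$. By cofinality, there is an $\ell > j$ with $d_\ell - d_j \ge n$. The first property gives $t^{d_\ell - d_j}w_j \in Y$, and repeated use of the second gives $w_\ell \in Y$.

If $w_i \in Y$, then $t^{\delta_{i+1}}w_i \in Y$, and therefore $w_{i+1}, u_{i+1} \in Y$. Thus $Y$ contains $u_i$ for all $i > \ell$, and so $V \subset Y$. In particular, $W \subset Y$. The same step now shows that $Y$ contains $w_j$ for all $w \in W$ and all $j$, and hence every $t^n w_j$.
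\end{proof}

\begin{proposition}\label{prop:connect}
The $k$-graph $\Lambda = \theta^*\Omega'$ has Kirchberg type, and $\bK\Lambda \simeq \bL\Omega$. Its vertex set and vertex matrices depend only on those of $\Omega$, on $h$ and $W$, and on the sequences $(u_j)$ and $(d_j)$.
\end{proposition}

\begin{proof}
The equivalence follows from Proposition~\ref{prop:change} and Lemma~\ref{lem:sameK}. The vertex matrices are $1+N_i$, so the last assertion follows from Explanation~\ref{expl:matrices}. Since $N_i v \ne 0$, each $v\Lambda^{e_i}$ has at least two elements. By Lemma~\ref{lem:connected}, $\Lambda$ is strongly connected.

It remains to show that $\Lambda$ is aperiodic and has infinitely many vertices. By Explanation~\ref{expl:matrices}, each path $\lambda$ of $\Lambda$ satisfies
\begin{equation}\label{eq:height}
  h(s(\lambda)) \le h(r(\lambda)) + |d(\lambda)|.
\end{equation}
Fix $w \in W$. It lies in $V'$ because $\delta_1 \ne 0$. The sum of the sources of the paths in $w\Lambda^n$ is
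\[
  \prod_i (1+N_i)^{n_i}\, w = [t^n w] + \big(\text{a sum of terms } [t^m w] \text{ with } m < n\big).
\]
By (a), exactly one path $\lambda_n \in w\Lambda^n$ has source of height $|n|$. For $m \le n$, factor $\lambda_n = \mu\nu$ with $d(\mu) = m$. Applying \eqref{eq:height} to both factors shows that $s(\mu)$ has height $|m|$. So $\mu = \lambda_m$, and $z = (\lambda_n)$ is an infinite path.

By (b), the vertices $s(\lambda_n)$ are pairwise distinct. Hence $\Lambda^0$ is infinite and the shifts of $z$ are pairwise distinct. By strong connectivity, each vertex is the range of an infinite path $\mu z$. If $\sigma^m(\mu z) = \sigma^n(\mu z)$, then applying $\sigma^{d(\mu)}$ gives $\sigma^m z = \sigma^n z$, so $m=n$.
\end{proof}

We can now assemble the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Statement \eqref{it:kirch} implies \eqref{it:graph}, and \eqref{it:graph} implies \eqref{it:dim} by Lemma~\ref{lem:necessary}. Suppose \eqref{it:dim} holds. Proposition~\ref{prop:graded} gives a nonempty graded $k$-graph $\Omega$ with $\bL\Omega \simeq E$. Proposition~\ref{prop:connect} then gives a $k$-graph $\Lambda$ of Kirchberg type with $\bK\Lambda \simeq E$.
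\end{proof}

\section{Applications to $C^*$-Algebras and Groupoids}\label{sec:app}

In this section we combine the constructions above with the comparisons of Section~\ref{sec:compare}.

\subsection*{Kirchberg Algebras}

The Kirchberg--Phillips theorem states that two stable UCT Kirchberg algebras are isomorphic if they have isomorphic $K_0$ and $K_1$ groups \cite[8.4.1]{Ro}.

\begin{corollary}\label{cor:kirchberg}
Every stable UCT Kirchberg algebra is isomorphic to $C^*(\Lambda)$ for a 2-graph $\Lambda$ of Kirchberg type. Hence every UCT Kirchberg algebra is Morita equivalent to a 2-graph algebra.
\end{corollary}

\begin{proof}
The $K$-groups $G_0$ and $G_1$ of the given algebra are countable. Let
\[
  E = \Sph G_0 \vee \Sigma\,\Sph G_1,
\]
where $\Sph G$ is the Moore spectrum of $G$. By Theorem~\ref{thm:main}, $E \simeq \bK\Lambda$ for a 2-graph of Kirchberg type. By Proposition~\ref{prop:KU}, $K_i(C^*(\Lambda)) \cong KU_i(E) \cong G_i$ for $i = 0,1$. Now apply Lemma~\ref{lem:type} and the Kirchberg--Phillips theorem.
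\end{proof}

\begin{remark}
The rank cannot be lowered, because $K_1$ of a 1-graph algebra is free. In the proof, Proposition~\ref{prop:KU} can be replaced by Evans's formulas $K_0 \cong H_0 \oplus H_2$ and $K_1 \cong H_1$ for 2-graphs \cite[Section~3]{Ev}, where $H_*$ is the Koszul homology in Lemma~\ref{lem:necessary}. Our graphs have infinitely many vertices, and we do not determine the range of these invariants on finite $k$-graphs.
\end{remark}

\subsection*{Ample Groupoids}

Li \cite[Theorems~A and~B]{Li} proves two statements about the spectrum $E$ of an ample groupoid $\cG$ with locally compact Hausdorff unit space. First, $H_*(\cG) \cong H_*(E;\ZZ)$. Second, suppose that $\cG$ is minimal, has comparison, and has no isolated units. Then its topological full group has the homology of the base component $\Omega^\infty_0E$. Purely infinite minimal groupoids satisfy these hypotheses.

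\begin{corollary}\label{cor:groupoids}
Suppose $E$ is a connective spectrum with countable homotopy groups. Then $E$ is Li's spectrum of a second countable Hausdorff ample groupoid on the Cantor set that is amenable, minimal, topologically principal, and purely infinite. Its topological full group has the homology of $\Omega^\infty_0E$.

In particular, every sequence of countable abelian groups is the homology of such a groupoid.
\end{corollary}

\begin{proof}
Take $\Lambda$ from Theorem~\ref{thm:main}~\eqref{it:kirch} with $k=\infty$, and restrict $\cG_\Lambda$ to some $Z(v)$. By Lemma~\ref{lem:type}, the restriction has the stated properties; pure infiniteness excludes isolated points, so $Z(v)$ is a Cantor set. By minimality, each object of $\cB$ is isomorphic to a list of subsets of $Z(v)$. So the restriction has spectrum $K\cB$, which is $E$ by Proposition~\ref{prop:Li}. The remaining assertions follow from Li's theorems, taking a wedge of suspended Moore spectra for the last one.
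\end{proof}

\subsection*{The HK Conjecture and Factorization Rules}

Matui's HK conjecture \cite{Ma2} predicts
\[
  K_i(C_r^*(\cG)) \cong \bigoplus_{n \ge 0} H_{2n+i}(\cG), \qquad i=0,1,
\]
for minimal, topologically principal, ample groupoids on the Cantor set. Counterexamples coming from odometers were found by Scarparo \cite{Sc} and Deeley \cite{De}. Like Deeley's, the following one uses the difference between torsion in $K$-theory and in homology.

\begin{theorem}\label{thm:rank3}
There are 3-graphs $\Lambda$ and $\Lambda'$ of Kirchberg type, with the same skeleton, such that
\[
  K_0(C^*(\Lambda)) \cong \ZZ/4 \qquad\text{and}\qquad K_0(C^*(\Lambda')) \cong \ZZ/2 \oplus \ZZ/2.
\]
The HK conjecture fails for $\cG_\Lambda$ and for its restriction to each $Z(v)$.
\end{theorem}

\begin{proof}
Suppose $Y$ is a space and $\chi \colon Y \to B\Sigma_2 \subset \bF(*)$ classifies a double cover. The composite
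\[
  Y \xrightarrow{(\chi,\,\mathrm{unit})} \bF(*) \times \bF Y \xrightarrow{\ S\ } \bF Y
\]
extends to an endomorphism $\tau$ of $\bF Y$, naturally in spaces over $B\Sigma_2$. On $\Sigma^\infty_+Y$ it is the cap product with the stable cohomotopy class of $\chi$. So on $KU^*(Y)$ it is multiplication by the permutation bundle of the cover. If $Y$ is a set, then the matrix of $\tau$ is twice the identity.

Let $\Theta$ be the simplicial set of an ordered triangulation of $\RP^2$, and choose a double cover of $\RP^2$. This makes $\Theta$ a simplicial object in spaces over $B\Sigma_2$. So $\tau$ is an endomorphism of the termwise free, 2-skeletal object $D = \bF\Theta$. By Lemmas~\ref{lem:M} and~\ref{lem:Phi},
\[
  \Omega = \bM\big(\Phi_2D \xleftarrow{\ \Phi_2\tau\ } \Phi_2D \to 0\big)
\]
is a graded 3-graph, and $\bL\Omega$ is the cofiber $E$ of $K\tau$ on $\Sigma^\infty_+\RP^2$.

The map $\Phi_2\tau$ is a sum of components of $\tau$, so its matrix is twice the identity. Hence the vertices, vertex matrices, heights, and set $W$ of $\Omega$ do not depend on the cover. Apply Proposition~\ref{prop:connect}, with the same sequences $(u_j)$ and $(d_j)$, to the nontrivial cover and to the trivial cover. This gives 3-graphs $\Lambda$ and $\Lambda'$, respectively, of Kirchberg type and with the same skeleton.

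Let $\ell$ be the complexified tautological line bundle, and put $x = \ell-1$. Then
\[
  KU^0(\RP^2) = \ZZ[x]/(2x, x^2) \qquad\text{and}\qquad KU^1(\RP^2) = 0.
\]
The permutation bundle is $1+\ell = 2+x$ for the nontrivial cover and $2$ for the trivial cover. The groups $KU^0(E)$ and $KU^1(E)$ are the kernel and cokernel of multiplication by this element. The kernel is $\ZZ/2$ in both cases. The cokernels are
\[
  (\ZZ \oplus \ZZ/2)/\langle(2,1)\rangle \cong \ZZ/4
  \qquad\text{and}\qquad \ZZ/2 \oplus \ZZ/2,
\]
respectively. Since $E$ is a finite spectrum and these groups are finite, the universal coefficient theorem gives $KU_0(E) \cong \mathrm{Ext}(KU^1(E),\ZZ)$. Proposition~\ref{prop:KU} now gives the stated $K_0$ groups.

Finally, $\bK\Lambda' \simeq \Sigma^\infty_+\RP^2 \wedge \Sph/2$. By Lemma~\ref{lem:necessary}, $\bK\Lambda$ has the same homology as $\bK\Lambda'$. So Proposition~\ref{prop:Li} and Li's first theorem give $H_*(\cG_\Lambda) \cong H_*(\RP^2;\ZZ/2)$. The even part is $\ZZ/2 \oplus \ZZ/2$, which is not $\ZZ/4$. Restriction to the full clopen set $Z(v)$ changes neither invariant.
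\end{proof}

No such pair exists with a single vertex. Independence of the factorization rules in that case was raised by Barlak, Omland, and Stammeier \cite{BOS} and studied in \cite{FGS}. The examples that come from integral dynamics were computed by Bruce, Kubota, and Takeishi \cite{BKT}.

\begin{proposition}\label{prop:onevertex}
Suppose $k$ is finite and $\Lambda$ is a $k$-graph with one vertex and $n_i \ge 1$ edges of color $i$. Then $K_*(C^*(\Lambda))$ depends only on $n_1,\ldots,n_k$.
\end{proposition}

\begin{proof}
Let $n = n_1 \cdots n_k$. By Proposition~\ref{prop:Li}, $\bK\Lambda$ is the homotopy orbit spectrum of an action of $\ZZ^k$ on $\Sph[1/n]$. By Proposition~\ref{prop:KU}, it suffices to determine the induced action on $KU[1/n]$. This action is classified by a pointed map
\[
  B\ZZ^k \to BGL_1\Sph[1/n] \to BGL_1KU[1/n],
\]
in which the second arrow is an infinite loop map.

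The torus $B\ZZ^k$ splits stably as a wedge of spheres, so the composite is determined by its components on those spheres. On the circles they are the units $n_i$. On a sphere of dimension $p \ge 2$, the component lies in the image of the finite group $\pi_{p-1}\Sph[1/n]$ in the torsion-free group $\pi_{p-1}KU[1/n]$. So it is zero.
\end{proof}

\end{document}
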